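\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\inner}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Two-valued optimal transport between convex boundaries]{Optimal regularity of two-valued optimal transport between convex boundaries}
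\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Optimal transport for the ambient quadratic cost between two smooth, uniformly convex hypersurfaces in $\R^{n+1}$ is carried by two maps, as shown by Gangbo and McCann. We determine the regularity of these maps, with no assumption that the measures are close. For densities bounded away from zero and infinity both maps are globally bi-H\"older, which proves a conjecture of Gangbo and McCann. For continuous densities the transport stays away from the set where the cost degenerates; jumps by a combined factor less than $9$ are allowed, and $9$ is sharp. For smooth densities both maps are bi-Lipschitz and are smooth off a free boundary, across which $C^1$ regularity can fail. On the sphere we also find, in every dimension, the sharp bound on the oscillation of the densities which guarantees a Monge solution.
\end{abstract}
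\maketitle

\section{Introduction}
Let $\mu$ and $\bar\mu$ be Borel probability measures on compact sets $M,\bar M\subset\R^{n+1}$, and let $c(X,Y):=|X-Y|^2/2$. A \emph{Kantorovich solution} is a minimizer of $\int c\,d\gamma$ among measures $\gamma$ on $M\times\bar M$ with marginals $\mu$ and $\bar\mu$. A \emph{Monge solution} is a Borel map $T$ for which $(\mathrm{Id}\times T)_\#\mu$ is a Kantorovich solution.

Throughout the paper $n\geq1$, and $M=\partial\Omega$, $\bar M=\partial\Lambda$ are smooth boundaries of convex bodies with positive principal curvatures. The measures are $\mu=\rho\,d\Hn$ and $\bar\mu=\bar\rho\,d\Hn$, where $\rho,\bar\rho$ are Borel functions bounded away from zero and infinity. With $N$ and $\bar N$ the outward unit normals, we put
\[
\theta(X,Y):=\inner{N(X)}{\bar N(Y)}.
\]
The cost is not twisted on $M\times\bar M$, and its mixed Hessian is singular where $\theta=0$. Gangbo and McCann \cite{GM} proved that the Kantorovich solution $\gamma$ is nevertheless unique, and that the contact set $\Gamma\supset\spt\gamma$ of the dual problem consists of two graphs. The part where $\theta\geq0$ is the graph of a homeomorphism $T^+:M\to\bar M$, the \emph{outer map}. The part where $\theta<0$ is the graph of a homeomorphism $T^-:S_2\to\bar S_2$ between subsets of $M$ and $\bar M$, the \emph{inner map}. We write $\bar T^\pm$ for the inverses. Mass can split on the \emph{bivalent set} $S_2$, and the two branches can merge on the \emph{degenerate set}
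\[
S_0:=\{X\in M\mid\theta(X,T^+X)=0\}.
\]

Gangbo and McCann conjectured that $T^+$ is H\"older continuous away from $S_0$. McCann and Sosio \cite{MS} obtained local estimates off $S_0$, with exponent $1/(4n-1)$, when both surfaces are spheres. They left open the case of general bodies and the behavior at $S_0$. Global regularity has been proved under hypotheses which prevent splitting altogether: by Kitagawa and Warren \cite{KW} on the sphere, and by Jeong and Kitagawa \cite{JK} for two measures on one $C^1$ convex boundary that are close in the Monge-Kantorovich distance.

Our goal is to treat the problem with no such restriction. The first result proves the conjecture, with an estimate that is uniform across $S_0$.

\begin{thm}\label{thm: holder}
The maps $T^\pm$ and $\bar T^\pm$ are H\"older continuous with exponent $1/(2n-1)$ on their entire domains. The H\"older constants depend only on $\Omega$, $\Lambda$, and the upper and lower bounds of $\rho$ and $\bar\rho$.
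\end{thm}

The second shows that degeneracy can only be produced by large jumps of the densities. Define
\[
Q(r):=\sup_{|X-X'|\leq r}\frac{\rho(X)}{\rho(X')}\cdot\sup_{|Y-Y'|\leq r}\frac{\bar\rho(Y)}{\bar\rho(Y')}.
\]

\begin{thm}\label{thm: stay away}
For each $Q_0<9$ there is $c_0=c_0(\Omega,\Lambda,Q_0)>0$ such that if $Q(r_0)\leq Q_0$ for some $r_0\in(0,1]$, then $|\theta|\geq c_0r_0$ on $\Gamma$. In particular, $S_0=\emptyset$ whenever $\rho$ and $\bar\rho$ are continuous.
\end{thm}

The constant $9$ is sharp in every dimension, by Example~\ref{ex: nine}. Theorem~\ref{thm: stay away} leads to our main regularity result.

\begin{thm}\label{thm: optimal}
Suppose $\rho$ and $\bar\rho$ are smooth. Then $S_2$ and $\bar S_2$ are compact, and $T^+$ and $T^-$ are bi-Lipschitz. Moreover $T^-$ is smooth in the interior of $S_2$, and $T^+$ is smooth outside the closed, nowhere dense set $\partial S_2\cup\bar T^+(\partial\bar S_2)$.
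\end{thm}

Example~\ref{ex: not C1} shows that $T^+$ need not be $C^1$. It also shows that $\partial S_2$ can have positive measure, so smoothness of the data does not by itself make the free boundary regular.

Finally we return to the question of \cite{KW,JK}, of when a Monge solution exists. Let
\begin{equation}\label{eqn: Kn}
W(\sigma):=\int_0^\sigma\sin^{n-1}t\,dt,\qquad K_n:=\frac{W(3\pi/4)}{W(\pi/4)}.
\end{equation}
Thus $K_1=3$, $K_2=3+2\sqrt2$, and $K_n$ grows exponentially with $n$.

\begin{thm}\label{thm: sphere}
Let $M=\bar M=\Sn$. If
\[
\frac{\sup\rho}{\inf\rho}\cdot\frac{\sup\bar\rho}{\inf\bar\rho}<K_n^2,
\]
then $S_0=S_2=\emptyset$ and $T^+$ is a Monge solution, which is a smooth diffeomorphism if the densities are smooth. If $K_n^2$ is replaced by any larger number, a Monge solution can fail to exist, even for smooth densities.
\end{thm}

The arguments of \cite{KW,JK} keep the transport near the diagonal by making the gradient of the potential small. We work instead with the duality gap, as a function of two points, and bound it from below by a barrier. The inequalities defining the two branches then behave like the constraint in a two-membrane problem. Inside $S_2$ the potential solves a local elliptic equation with three determinants, which is not concave in general, and we prove a Liouville theorem for it. We use uniform convexity throughout, so our results do not contain those of \cite{JK} on bodies that are only $C^1$.

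\subsection{Literature and applications}
The problem was introduced in \cite{GM} as a way of comparing shapes. In that application the two surfaces differ and the measures need not be close. For $n=1$, \cite{MS} reports bi-Lipschitz estimates for $T^+$, and a theorem of Ahmad that $S_0$ has at most two points. Humbert and Molinet \cite{HM} give a criterion for a Monge solution in terms of the potential. Kim and McCann \cite{KM} showed that $c$ satisfies the strong Ma-Trudinger-Wang condition on $\{\theta>0\}$. The theory for such costs \cite{MTW,TW,Loeper,Liu,LTW} applies locally where there is neither splitting nor degeneracy. The recent bi-H\"older theorem \cite{OAI} under the weak Ma-Trudinger-Wang condition concerns the squared Riemannian distance, for which the transport is single valued.

We borrow several ideas. Theorem~\ref{thm: holder} adapts Loeper's argument \cite{Loeper} with a tube around a $c$-segment, and its exponent is the one found by Liu \cite{Liu} for nondegenerate costs. The barrier argument doubles variables as in \cite{CIL}, in the spirit of the two-point estimates of Andrews and Clutterbuck \cite{AC}; on the sphere we combine it with a continuity argument, as in \cite{KW}. For two-membrane problems with different operators see \cite{CDV}. Finding a subsolution among functions of the Hessian of a solution to a nonconcave equation is the strategy of Caffarelli and Yuan \cite{CY} and Collins \cite{Collins}. The passage from a Liouville theorem to regularity goes back to Yuan \cite{Yuan} and Huang \cite{Huang}, and the use of Savin's theorem \cite{Savin} for unique continuation is due to Armstrong and Silvestre \cite{AS}.

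\subsection{Outline}
Section~\ref{sec: prelim} recalls the structure of the solution and contains the counterexamples. Section~\ref{sec: pointwise} proves a pointwise estimate for $T^+$, which gives the H\"older bound and also a Lipschitz bound at bivalent points. Section~\ref{sec: two point} contains the two-point estimates, and Section~\ref{sec: liouville} studies the equation in the bivalent set. The main theorems are proved in Section~\ref{sec: proofs}.

\section{Preliminaries}\label{sec: prelim}
\subsection{Notation and dual potentials}
A bar denotes the object obtained by exchanging source and target, and every statement below has a barred counterpart. We write $P_X$ for orthogonal projection onto $T_XM$, $\nabla$ for the covariant derivative, and $h=dN>0$ for the second fundamental form. Symmetric operators are identified with quadratic forms. Unless stated otherwise, $a\lesssim b$ means $a\leq Cb$ with $C$ depending only on $\Omega$, $\Lambda$ and the density bounds, and $a\sim b$ means $a\lesssim b\lesssim a$.

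Uniform convexity gives
\begin{equation}\label{eqn: convex}
\inner{X-X'}{N(X)}\sim|X-X'|^2\qquad(X,X'\in M).
\end{equation}
For $p\in P_X(\Lambda)$, the line $p+\R N(X)$ meets $\Lambda$ in a segment. We label its endpoints $\cY^\pm(X,p)$ so that $\cY^+-\cY^-$ is a nonnegative multiple of $N(X)$. By \eqref{eqn: convex} on $\bar M$,
\begin{equation}\label{eqn: chord}
|\cY^+-\cY^-|\sim\theta(X,\cY^+)\sim-\theta(X,\cY^-),
\end{equation}
with constants depending only on the bodies. The maps $\cY^\pm$ are smooth where they differ. The map sending $(X,Y)$ to the other endpoint $Y+tN(X)$ of the segment through $Y$ is smooth on all of $M\times\bar M$. Indeed, if $\varphi$ is a smooth uniformly convex defining function of $\Lambda$, then $t$ is the zero of $\int_0^1\inner{D\varphi(Y+\sigma tN)}{N}\,d\sigma$, which has positive derivative in $t$.

Put $b(X,Y):=\inner XY$. By Kantorovich duality \cite[Theorem 5.10]{Villani} there are functions
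\[
u(X)=\max_{Y\in\bar M}\bigl(b(X,Y)-v(Y)\bigr),\qquad v(Y)=\max_{X\in M}\bigl(b(X,Y)-u(X)\bigr)
\]
such that $\gamma$ is supported in $\Gamma:=\{F=0\}$, where
\[
F(X,Y):=u(X)+v(Y)-b(X,Y)\geq0.
\]

\begin{thm}[{\cite[Theorem 3.8, Corollary 4.4]{GM}; see also \cite[Section 2]{MS}}]
The Kantorovich solution is unique. The sets $\Gamma\cap\{\theta\geq0\}$ and $\Gamma\cap\{\theta<0\}$ are the graphs of homeomorphisms $T^+:M\to\bar M$ and $T^-:S_2\to\bar S_2$. Moreover $u\in C^1(M)$, and $T^\pm X=\cY^\pm(X,\nabla u(X))$ on the respective domains.
\end{thm}

Since $\nabla u(X)=P_XY$ on $\spt\gamma$, the function $F$ is determined by the measures. By the Arzel\`a-Ascoli theorem it depends continuously on them, in the uniform norm.

Let $d(X):=\theta(X,T^+X)$. Define $\ell>0$ on $S_2$ by $T^+-T^-=\ell N$, and put $\ell:=0$ elsewhere. For $X\in S_2$ we have $F(X',T^+X)=F(X',T^-X)+\ell(X)\inner{X-X'}{N(X)}$. Hence
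\begin{equation}\label{eqn: growth}
F(X',T^+X)\geq\ell(X)\inner{X-X'}{N(X)}\qquad(X,X'\in M).
\end{equation}
In particular $T^+(S_2)\cap\bar S_2=\emptyset$, which is the sole supplier lemma of \cite{GM}.

Let $\gamma^-$ be the restriction of $\gamma$ to $\{\theta<0\}$. Its marginals $\mu^-\leq\mu$ and $\bar\mu^-=T^-_\#\mu^-\leq\bar\mu$ are concentrated on $S_2$ and $\bar S_2$. For Borel $E\subset M$,
\begin{equation}\label{eqn: balance}
\mu(E)-\mu^-(E)=\bar\mu(T^+E)-\bar\mu^-(T^+E),
\end{equation}
and the last term vanishes if $E\subset S_2$.

As $u$ is semiconvex, $\nabla u$ is differentiable almost everywhere. At such a point $X\notin S_0$ the map $T^+$ is differentiable, and the Hessian of $F(\cdot,T^+X)$ at $X$ is
\[
A^+:=\nabla^2u+\inner{T^+X}{N}h=P_X\,DT^+.
\]
By \eqref{eqn: growth}, $A^+\geq\ell h$. The map $P_X:T_Y\bar M\to T_XM$ has determinant $\pm\theta(X,Y)$, so the Jacobian of $T^+$ is $J=\det A^+/d$. The area formula and \eqref{eqn: balance} give $\int_E\bar\rho(T^+)J\,d\Hn\leq\mu(E)-\mu^-(E)$ for $E\subset S_2$. Consequently
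\begin{equation}\label{eqn: jacobian}
0<J(X)\leq\rho(X)/\bar\rho(T^+X)\qquad\text{for a.e. }X\in S_2.
\end{equation}

\begin{rmk}\label{rmk: monge}
A Monge solution exists if and only if $\gamma^-=0$, and then it equals $T^+$ a.e. Indeed, if $\gamma$ is induced by a map, then $\mu^-$ is the restriction of $\mu$ to some $E\subset S_2$, and the two preceding inequalities force $\Hn(E)=0$.
\end{rmk}

\subsection{Rotationally symmetric examples}
Let $M=\bar M=\Sn$. Write $\sigma(X)$ for the distance from $X$ to the north pole, and $\hat X$ for the reflection of $X$ in the equator. Fix $\sigma_0\in[\pi/4,\pi/2)$ and an increasing Lipschitz homeomorphism $\alpha:[0,\sigma_0]\to[0,\pi-2\sigma_0]$ with
\begin{equation}\label{eqn: example condition}
\int_\sigma^{\sigma_0}(\sin2t-\sin\alpha(t))\,dt\geq0\qquad(0\leq\sigma\leq\sigma_0).
\end{equation}
Extend $\iota(\sigma):=\pi-\sigma-\alpha(\sigma)$ to a decreasing involution of $[0,\pi]$, and extend $\alpha$ by the same formula, so that $\alpha\circ\iota=\alpha$. Let $T$ move points along meridians by $\sigma\mapsto\pi-\iota(\sigma)$. Define
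\[
U(\sigma):=-\tfrac12\cos2\sigma_0+\int_{\sigma_0}^\sigma\sin\alpha,\qquad G(\sigma,\sigma'):=U(\sigma)+U(\sigma')+\cos(\sigma+\sigma'),
\]
and take $u(X)=U(\sigma(X))$, $v(Y)=u(\hat Y)$. Then $u,v\in C^1$ and $F(X,Y)\geq G(\sigma(X),\sigma(\hat Y))$, with equality when $X,Y$ lie on a common meridian.

We claim that $F\geq0$. Differentiation shows $G(\sigma,\iota(\sigma))\equiv0$. The number $G(\sigma,\sigma)$ is twice the integral in \eqref{eqn: example condition}. It is nonnegative for $\sigma>\sigma_0$ too, because there $\max(0,\pi-2\sigma)\leq\alpha\leq\pi/2$, so that $\sin\alpha\geq\sin2\sigma$. At a minimum point of $F$ we have $|\nabla u(X)|=|P_XY|=|P_YX|=|\nabla v(Y)|$. So $\sigma(\hat Y)$ equals $\sigma(X)$ or $\iota(\sigma(X))$, and the claim follows. Any plan concentrated on $\{F=0\}$ is therefore optimal, and its outer map is $T$.

\begin{ex}[The constant $9$ is sharp]\label{ex: nine}
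Take $\sigma_0=\pi/4$ and $\alpha(\sigma)=2\sigma$. The Jacobian $J=|\iota'|(\sin\iota/\sin\sigma)^{n-1}$ of $T$ is bounded away from zero and infinity. It is continuous except at $\sigma=\pi/4$, where it jumps from $3$ to $1/3$. For constant $\bar\rho$ and $\rho=J\bar\rho$ we get $\lim_{r\to0}Q(r)=9$ and $S_0=\{\sigma=\pi/4\}$.
\end{ex}

\begin{ex}[Lipschitz regularity is sharp]\label{ex: not C1}
Let $\sigma_1=\pi/16$, $\sigma_2=\pi/8$ and $\sigma_0=\pi/4+\epsilon$, with $\epsilon>0$ small. On $[\sigma_2,\sigma_0]$ choose $\alpha$ smooth and strictly increasing, with $2\sigma-5\epsilon\leq\alpha\leq2\sigma$. Arrange that $\alpha=2\sigma$ near $\sigma_2$, and that near $\sigma_0$ the map $\iota$ is the smooth involution given by $\sigma+\iota=2\sigma_0+(\sigma-\iota)^2$. On this interval $\sin2\sigma-\sin\alpha\geq0$, with integral positive and $O(\epsilon)$. On $[\sigma_1,\sigma_2]$ put $\alpha=2\sigma+t\chi$, where $\chi\geq0$ is a fixed smooth function vanishing near $\sigma_2$, with $\chi(\sigma_1)=0<\chi'(\sigma_1)$. Choose the small number $t>0$ to give equality in \eqref{eqn: example condition} at $\sigma_1$, and put $\alpha=2\sigma$ on $[0,\sigma_1]$. Then \eqref{eqn: example condition} holds, and $F(X,\hat X)=0$ when $\sigma(X)\leq\sigma_1$.

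On $[\sigma_1,\pi-3\sigma_1]$ the function $f:=1-\iota'$ is smooth and $f\,d\sigma$ is $\iota$-invariant. Also $f(\sigma_1)>3f(\pi-3\sigma_1)$, since $\iota'(\sigma_1+)<-3$. Extend $f$ to $[0,\pi]$ so that $f/\sin^{n-1}$ is smooth, positive and constant near each endpoint, and so that $f^-(\sigma):=f(\sigma)-3f(\pi-3\sigma)>0$ on $(0,\sigma_1]$. Let $\mu$ be the rotationally symmetric measure under which $\sigma$ has law proportional to $f\,d\sigma$, and let $\bar\mu$ be its reflection. Both have smooth positive densities. Send the part of $\mu$ corresponding to $f^-$ by $X\mapsto\hat X$, and the rest by $T$. This is an optimal plan from $\mu$ to $\bar\mu$, and $T^+=T$ is not differentiable at $\sigma=\sigma_1$.

As a variant, take $\chi\not\equiv0$ compactly supported in $(\sigma_1,\sigma_2)$. On $[0,\sigma_1]$ let $\sin\alpha=\sin2\sigma+\zeta'$, where $0\leq\zeta\in C_c^\infty((0,\sigma_1))$ is small in $C^2$. Now $T$ is a smooth diffeomorphism, hence the outer map for a pair of smooth densities. In $\{\sigma\leq\sigma_1\}$ we have $S_2=\{\zeta(\sigma)=0\}$, whose boundary can have positive measure.
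\end{ex}

\section{A pointwise estimate for the outer map}\label{sec: pointwise}
We carry out the tube argument in the ambient space, where no nondegeneracy of the cost is needed.

\begin{prop}\label{prop: pointwise}
For all $X_0,X_1\in M$,
\[
|T^+X_1-T^+X_0|\bigl(|T^+X_1-T^+X_0|^2+\ell(X_0)\bigr)^{n-1}\lesssim|X_1-X_0|.
\]
\end{prop}

\begin{proof}
Write $r=|X_1-X_0|>0$, $\nu=N(X_0)$, $\ell=\ell(X_0)$, $Y_0=T^+X_0$ and $Y'=T^+X_1$. Let $Y_1:=\cY^+(X_0,P_{X_0}Y')$. Since $\theta(X_0,Y')\geq-Cr$, \eqref{eqn: chord} gives $|Y_1-Y'|\lesssim r$. Put
\[
E:=Y_1-Y_0,\qquad R:=|E|,\qquad L:=|P_{X_0}E|.
\]
We may assume $R>r$, so that $|Y'-Y_0|\lesssim R$. It suffices to prove $R(R^2+\ell)^{n-1}\lesssim r$.

\emph{Step 1: the $c$-segment.} For $t\in[0,1]$ let $Z_t:=Y_0+tE$, and write $Y_t:=\cY^+(X_0,P_{X_0}Z_t)=Z_t+\lambda_t\nu$. Then $\lambda_t\geq0$ and $d_t:=\inner{\nu}{\bar N(Y_t)}\geq0$. If $\inner E\nu\geq0$, then $R^2\lesssim-\inner{E}{\bar N(Y_0)}\leq L$. Otherwise $R^2\lesssim\inner E{\bar N(Y_1)}\leq L$. In both cases $R^2\lesssim L$. Next,
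\[
|Y_t-Y_0|^2\lesssim-\inner{Y_t-Y_0}{\bar N(Y_0)}\leq-t\inner E{\bar N(Y_0)}\lesssim tR^2,
\]
and likewise $|Y_t-Y_1|^2\lesssim(1-t)R^2$. So we can fix $t_0\in(0,1/2)$, with $t_0\sim1$, such that the continuous curve $\{Y_t\}_{t\in I}$, $I:=[t_0,1-t_0]$, has diameter at least $R/2$.

These bounds and \eqref{eqn: convex} also give $|\inner E{\bar N(Y_t)}|\lesssim R^2$. Hence
\[
Rd_t\leq(|\inner E\nu|+L)d_t\leq|\inner E{\bar N(Y_t)}|+2L\lesssim L.
\]
On the other hand, for $t\in I$,
\[
\lambda_td_t=(1-t)\inner{Y_t-Y_0}{\bar N(Y_t)}+t\inner{Y_t-Y_1}{\bar N(Y_t)}\gtrsim R^2.
\]
Thus $\lambda_t\gtrsim R^3/L$ on $I$. Put $\lambda:=\ell+R^3/L$, so that $\ell+R^2\leq\lambda\lesssim1$.

\emph{Step 2: the sources of a tube.} We have $\inner{X_1-X_0}{Y'-Y_0}\leq rL+Cr^2R\leq C'rL=:\epsilon$. It remains to prove
\begin{equation}\label{eqn: epsilon}
\epsilon\gtrsim RL\lambda^{n-1}.
\end{equation}
As $\lambda\lesssim1$, we may assume $\epsilon\leq c_1RL$ for a small constant $c_1$. Then $\tau:=\sqrt{\epsilon\lambda}\leq R$. The set $V$ of points of $\bar M$ within distance $\tau$ of $\{Y_t\}_{t\in I}$ therefore satisfies $\bar\mu(V)\gtrsim R\tau^{n-1}$.

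Let $(X,Y)\in\Gamma$ with $|Y-Y_t|\leq\tau$ and $t\in I$. Put $\xi:=X-X_0$ and $g:=-\inner\xi\nu\sim|\xi|^2$. Then
\begin{align*}
u(X)-u(X_0)&\geq\inner\xi{Y_0}+\ell g,\\
u(X)-u(X_0)&\geq\inner{X_1-X_0}{Y_0}+\inner{X-X_1}{Y'}\geq\inner\xi{Y'}-\epsilon\geq\inner\xi{Y_1}-\epsilon,\\
u(X)-u(X_0)&\leq\inner\xi Y\leq\inner\xi{Z_t}-\lambda_tg+\tau|\xi|,
\end{align*}
where the first line is \eqref{eqn: growth}. Average the first two lines with weights $1-t'$ and $t'$, where $t'=t\pm t_0/2$, and compare with the third. This gives
\[
|\inner\xi E|+\lambda|\xi|^2\lesssim\epsilon+\tau|\xi|.
\]
Therefore
\begin{equation}\label{eqn: slab}
|\xi|\lesssim\sqrt{\epsilon/\lambda}\leq\sqrt{c_1}\,L/R,\qquad|\inner\xi E|\lesssim\epsilon.
\end{equation}

\emph{Step 3: mass balance.} Write $M$ near $X_0$ as a graph over $T_{X_0}M$. On the ball of radius $C\sqrt{\epsilon/\lambda}$, the derivative of $\inner\xi E$ in the direction $P_{X_0}E/L$ is at least $L-C'R\sqrt{\epsilon/\lambda}\geq L/2$, provided $c_1$ is small. So the points satisfying \eqref{eqn: slab} form a set of measure $\lesssim(\epsilon/\lambda)^{(n-1)/2}\epsilon/L$. All the mass arriving in $V$ comes from this set, whence
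\[
R(\epsilon\lambda)^{(n-1)/2}\lesssim(\epsilon/\lambda)^{(n-1)/2}\epsilon/L.
\]
This is \eqref{eqn: epsilon}.
\end{proof}

\section{Two-point estimates}\label{sec: two point}
The constants in this section do not depend on the densities. For a $C^2$ function $\Psi$ defined near $(X,Y)\in M\times\bar M$, consider the quadratic form on $T_XM\times T_Y\bar M$ given by
\[
\cQ(\xi,\eta):=\inner{T^+X}{N}h(\xi,\xi)+\inner{\bar T^+Y}{\bar N}\bar h(\eta,\eta)+\nabla^2(b+\Psi)\bigl((\xi,\eta),(\xi,\eta)\bigr).
\]
If $\cB(\xi,\eta)$ is a bilinear form, $\cQ>2\cB$ means that $\cQ-2\cB$ is positive definite. Determinants are taken in orthonormal bases.

\begin{lem}\label{lem: two point}
Suppose $F-\Psi$ has a local minimum at $(X,Y)$, where $d(X),\bar d(Y)>0$, and $\cQ>2\cB$. Then
\[
(\det\cB)^2\leq K\bar K\,d(X)\,\bar d(Y)
\]
in each of the following cases.
\begin{enumerate}
\item $\nabla u$ and $\nabla v$ are differentiable at $X$ and $Y$, and $K=J(X)$, $\bar K=\bar J(Y)$.
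\item $\Hn(T^+E)\leq K\Hn(E)$ for all open sets $E$ in a neighborhood of $X$, and $\Hn(\bar T^+E)\leq\bar K\Hn(E)$ for all open sets $E$ in a neighborhood of $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
If two quadratic forms satisfy $A\oplus\bar A>2\cB$, they are positive definite, and taking a Schur complement gives $\det A\det\bar A\geq(\det\cB)^2$. In case (1), minimality gives $A^+\oplus\bar A^+\geq\cQ$, and we are done.

In case (2), apply the theorem on sums \cite[Theorem 3.2]{CIL} in normal coordinates. Since $\cQ>2\cB$ is strict, it yields forms with $A\oplus\bar A>2\cB$ such that
\[
A=\lim_{i\to\infty}A_i,\qquad A_i:=\nabla^2\phi_i(X_i)+\inner{T^+X_i}{N(X_i)}h.
\]
Here $X_i\to X$ and $\phi_i\in C^2$ touches $u$ from below at $X_i$; the form $\bar A$ is a limit of the same kind. It suffices to show $\det A_i\leq Kd(X_i)$ for large $i$.

Fix such an $i$, so that $A_i>0$. After an arbitrarily small perturbation, $\phi:=\phi_i$ touches strictly. The $C^1$ map $T_\phi:=\cY^+(\cdot,\nabla\phi)$ sends $X_i$ to $T^+X_i$, with Jacobian $\det A_i/d(X_i)$ there. Take a small geodesic ball $B$ about $X_i$ such that, for all $Y'$ near $T^+X_i$, the function $\phi-b(\cdot,Y')$ is convex on $B$ and $\theta(\cdot,Y')>0$ on $B$. The open sets $E_t:=\{u<\phi+t\}\cap B$ shrink to $X_i$ as $t\searrow0$.

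Let $t$ be small, $X'\in E_t$ and $Y'=T_\phi(X')$. Then $\phi-b(\cdot,Y')$ is minimal on $B$ at $X'$. So $u-b(\cdot,Y')$ is smaller at $X'$ than on $\partial E_t$, and has a critical point $X''\in E_t$. As $\theta(X'',Y')>0$, this means $Y'=T^+X''$. Thus $T_\phi(E_t)\subset T^+(E_t)$. Comparing measures and letting $t\searrow0$ finishes the proof.
\end{proof}

We now compute $\cQ$ for a family of barriers near $\{\theta=0\}$. Put $s:=-\theta$, and on $\{|s|<1\}$ define
\[
e:=P_X\bar N=\bar N+sN,\qquad\bar e:=P_YN=N+s\bar N,
\]
\[
\kappa:=h(e,e),\qquad\bar\kappa:=\bar h(\bar e,\bar e),\qquad m:=1/(\kappa\bar\kappa).
\]

\begin{lem}\label{lem: expansion}
Let $\beta(s)$ be an affine function with slope $k\in(0,1]$, let $\Phi'(s)=(\beta(s)^2-s^2)/2$, and let $\Psi=m\Phi(s)$. Suppose $(X,Y)$ is a critical point of $F-\Psi$ at which
\begin{equation}\label{eqn: regime}
\beta>0,\qquad|s|\leq C_1\beta,\qquad s+\beta\geq\beta/C_1,\qquad|\Phi|\leq C_1\beta^3.
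\end{equation}
If $\beta$ is small enough at this point, then
\[
|T^+X-Y|+|\bar T^+Y-X|=O(\beta),\qquad d(X)=\beta+O(\beta^2),\qquad\bar d(Y)=\beta+O(\beta^2),
\]
and there is a bilinear form $\cB$ with $\cQ>2\cB$ and $|\det\cB|=(1+2k)\beta+O(\beta^2)$. The smallness threshold and the implied constants depend only on $\Omega$, $\Lambda$ and $C_1$.
\end{lem}

\begin{proof}
At the point we have $\Phi'=O(\beta^2)$ and $\Phi''=k\beta-s$. Also $\nabla_Xs=-he$ and $\nabla_Ys=-\bar h\bar e$. The vector $w:=\nabla_X\Psi=-m\Phi'he+O(\beta^3)$ is $O(\beta^2)$, and satisfies $\inner w{\bar N}=\inner we=-\Phi'/\bar\kappa+O(\beta^3)$.

Since $\nabla u(X)=P_XY+w$, the point $T^+X=Y+w+\lambda N$ is where the line $t\mapsto Y+w+tN$ leaves $\Lambda$. Let $\varphi$ be the signed distance to $\bar M$, negative inside $\Lambda$. For $t=O(\beta)$, Taylor expansion at $Y$ gives
\[
\varphi(Y+w+tN)=-\frac{\Phi'}{\bar\kappa}-st+\frac{\bar\kappa t^2}2+O(\beta^3)=\frac{(\bar\kappa t-s)^2-\beta^2}{2\bar\kappa}+O(\beta^3),
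\]
with $t$-derivative $\bar\kappa t-s+O(\beta^2)$. Hence $\lambda=(s+\beta)/\bar\kappa+O(\beta^2)$. The derivative at $t=\lambda$ is $d(X)$, so $d(X)=\beta+O(\beta^2)$. The same argument applies to $\bar T^+Y$, with $\bar\lambda:=\inner{\bar T^+Y-X}{\bar N}=(s+\beta)/\kappa+O(\beta^2)$.

The Hessian of $b$ is $-\inner YNh(\xi,\xi)-\inner X{\bar N}\bar h(\eta,\eta)+2\inner\xi\eta$. With $x:=h(e,\xi)$ and $y:=\bar h(\bar e,\eta)$, we get
\[
\cQ=\lambda h(\xi,\xi)+\bar\lambda\bar h(\eta,\eta)+2\inner\xi\eta+m(k\beta-s)(x+y)^2+O(\beta^2)(|\xi|^2+|\eta|^2).
\]
Absorb the error into the first two terms, whose coefficients remain positive by \eqref{eqn: regime}. Then use $x^2\leq\kappa h(\xi,\xi)$ and $y^2\leq\bar\kappa\bar h(\eta,\eta)$. For a suitable $C$ and $(\xi,\eta)\neq0$ this gives
\begin{align*}
\cQ&>2\inner\xi\eta+m(s+\beta-C\beta^2)(x^2+y^2)+m(k\beta-s)(x+y)^2\\
&=2\inner\xi\eta+m\bigl((1+k)\beta-C\beta^2\bigr)(x^2+y^2)+2m(k\beta-s)xy\\
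&\geq2\inner\xi\eta+2m\omega xy,\qquad\text{where }\omega:=(1+2k)\beta-s-C\beta^2.
\end{align*}
Let $\cB:=\inner\xi\eta+m\omega xy$. Complete an orthonormal basis of $T_XM\cap T_Y\bar M$ by $e/|e|$ in $T_XM$, and by $\bar e/|\bar e|$ in $T_Y\bar M$. In these bases $\inner\xi\eta$ has matrix $\operatorname{diag}(1,\dots,1,s)$. The form $m\omega xy$ has entries $O(\beta)$, and its last diagonal entry is $\omega/(1-s^2)$. Thus $\det\cB=s+\omega+O(\beta^2)$.
\end{proof}

On the sphere the computation can be done exactly and globally.

\begin{prop}\label{prop: sphere}
Let $M=\bar M=\Sn$ and $1<K<K_n$. There is $c(n,K)>0$ such that if $\gamma^-=0$ and $Q(2)<K^2$, then $F\geq c(n,K)$ on $\{\theta\leq0\}$.
\end{prop}

\begin{proof}
With $W$ as in \eqref{eqn: Kn}, define $\sigma_0\in(\pi/4,\pi/2)$ by $W(\pi-\sigma_0)=KW(\sigma_0)$. On $[0,\sigma_0]$ define $\tau(\sigma)$ by $W(\tau)=KW(\sigma)$, and let $\alpha:=\tau-\sigma$. Then $\tau$ extends to a smooth odd function, and
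\begin{equation}\label{eqn: tau}
\tau'(\sin\tau/\sin\sigma)^{n-1}=K,\qquad\tau'(0)^n=K.
\end{equation}
The quotient $W(\sigma)/(\sigma W'(\sigma))=\int_0^1(\sin t\sigma/\sin\sigma)^{n-1}dt$ is nondecreasing on $(0,\pi)$, because $x\cot x$ is decreasing. Since $\tau>\sigma$, it follows that $\sigma\tau'/\tau\geq1$. Hence $\alpha'>0$ and $\tau/\sigma\leq(\pi-\sigma_0)/\sigma_0<3$. So $0<\alpha<\min(2\sigma,\pi-2\sigma)$ on $(0,\sigma_0)$, and
\[
\Psi(\sigma):=2\int_\sigma^{\sigma_0}(\sin2t-\sin\alpha(t))\,dt>0\qquad(0\leq\sigma<\sigma_0).
\]
Now regard $\sigma$ as the function $\frac12\dist(X,-Y)$ on $\Sn\times\Sn$. Then $b=\theta=-\cos2\sigma$, and $\Psi$ is smooth on $\{\sigma<\sigma_0\}$, being even in $\sigma$. It suffices to show that $F\geq\Psi$ on $\{\sigma\leq\sigma_0\}$.

If this fails, $F-\Psi$ has a negative minimum at some $(X,Y)$ with $\sigma<\sigma_0$. Since $\frac d{d\sigma}(b+\Psi)=2\sin\alpha$, we have $|\nabla u(X)|=|\nabla v(Y)|=\sin\alpha$. Thus $d(X)=\bar d(Y)=\cos\alpha>0$.

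Suppose $\sigma>0$. Use a parallel orthonormal frame along the geodesic from $X$ to $Y$, with last vector tangent to it. The Hessian of the spherical distance gives
\[
\cQ=\cos\alpha\,(|\xi|^2+|\eta|^2)+\frac{\alpha'\cos\alpha}2(\xi_n-\eta_n)^2+\frac{\sin\alpha}{\sin2\sigma}\sum_{i<n}\bigl(\cos2\sigma\,(\xi_i^2+\eta_i^2)+2\xi_i\eta_i\bigr).
\]
This is a sum of blocks $a_i(\xi_i^2+\eta_i^2)\pm2c_i\xi_i\eta_i$ with $c_i\geq0$. For $i<n$ we have $a_i=\sin(\sigma+\tau)/\sin2\sigma>0$ and $a_i+c_i=\sin\tau/\sin\sigma$. Also $a_n>0$ and $a_n+c_n=\tau'\cos\alpha$. If instead $\sigma=0$, then $\cQ=|\xi|^2+|\eta|^2+\frac12\alpha'(0)|\xi+\eta|^2$, which has the same form with $a_i+c_i=\tau'(0)$.

In both cases $\prod_i(a_i+c_i)=K\cos\alpha$ by \eqref{eqn: tau}, and $\cB:=\sum_i\pm(a_i+c_i-\epsilon)\xi_i\eta_i$ satisfies $\cQ>2\cB$ for small $\epsilon>0$. As $T^+_\#\mu=\bar\mu$, Lemma~\ref{lem: two point}(2) applies with the constants $\sup\rho/\inf\bar\rho$ and $\sup\bar\rho/\inf\rho$. Letting $\epsilon\to0$ gives $K^2\leq Q(2)$, a contradiction.
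\end{proof}

\section{The equation in the bivalent set}\label{sec: liouville}
We recall Savin's theorem \cite[Theorem 1.1]{Savin}. Let $\cG(A,p,x)$ be continuous and nondecreasing in the symmetric matrix $A$, with $\cG(0,0,x)=0$ for $x\in B_1$. Suppose $\cG$ is uniformly elliptic and bounded in $C^2$ on $\{|A|,|p|\leq\varrho\}$. Then every viscosity solution of $\cG(D^2w,Dw,x)=0$ in $B_1$ with sufficiently small $L^\infty$ norm is bounded in $C^{2,1/2}(B_{1/2})$. The threshold and the bound depend only on $n$, $\varrho$, the ellipticity constants and the $C^2$ bound. We use the following standard consequence.

\begin{lem}\label{lem: savin}
Let $\cF_j\to\cF$ smoothly on a neighborhood $\mathcal U$ of a point $(A_0,p_0,x_0)$ at which $\cF=0$ and $D_A\cF>0$. Let $w_j$ be viscosity solutions of $\cF_j=0$ in a fixed ball about $x_0$, with respect to test functions whose jets lie in $\mathcal U$. Suppose $w_j\to w$ uniformly, and $w$ has a second order Taylor expansion at $x_0$ with gradient $p_0$ and Hessian $A_0$. Then on some ball about $x_0$, the $w_j$ are smooth for large $j$ and converge smoothly.
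\end{lem}

\begin{proof}
Let $q$ be the Taylor polynomial. The function $w_j^r(x):=r^{-2}(w_j-q)(x_0+rx)$ solves an equation $\cF_j^r=0$ in $B_1$. As $r\to0$ and $j\to\infty$, $\cF_j^r$ converges smoothly to $\cF(A_0+A,p_0,x_0)$ for small $(A,p)$. By Schauder theory and the implicit function theorem, $\cF_j^r=0$ has a smooth solution $\phi$ vanishing on $\partial B_1$, with $\|\phi\|_{C^4}\to0$ in this limit. Put $\cG(A,p,x):=\cF_j^r(A+D^2\phi,p+D\phi,x)$.

Let $0\leq\chi(A,p)\leq1$ be a cutoff equal to $1$ near the origin, supported in a fixed ball where $\cG$ is uniformly elliptic. With $\cG_\pm$ the positive and negative parts, the operator
\[
\sup_{A'\leq A}(\chi\cG_+)(A',p,x)-\sup_{A'\geq A}(\chi\cG_-)(A',p,x)
\]
is continuous, nondecreasing in $A$, and equal to $\cG$ where $\chi=1$. The function $w_j^r-\phi$ is a viscosity solution for it with respect to all test functions. Fix $r$ small and take $j$ large. By Savin's theorem $w_j^r-\phi$ is bounded in $C^{2,1/2}(B_{1/2})$, and by interpolation it is small in $C^2$. Schauder estimates complete the proof.
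\end{proof}

Fix constants $a_1,a_2,a_3>0$ and positive definite matrices $L,L'$. Define
\begin{equation}\label{eqn: Sigma}
\begin{aligned}
\cF(A)&:=a_1\det(A+L)+a_2\det A-a_3\det(I+L'A)-1,\\
\Sigma&:=\{A\geq0\mid\cF(A)=0,\ a_1\det(A+L)\leq1\}.
\end{aligned}
\end{equation}
In the transport problem, the inequality in $\Sigma$ says that the inner map carries nonnegative mass. For $A>0$ put
\begin{gather*}
f_1:=\log\det(A+L),\qquad f_2:=-\log\det(A^{-1}+L'),\qquad f_3:=\log\det A,\\
g_1:=a_1e^{f_1},\qquad g_2:=a_3e^{f_3-f_2},\qquad g_3:=(a_2-a_3e^{-f_2})e^{f_3},\\
G:=A^{-1},\qquad H:=(A+L)^{-1},\qquad H':=(A+(L')^{-1})^{-1}.
\end{gather*}
Then $\cF=g_1+g_3-1$ and $D\cF=\sum_ig_iDf_i$, and $g_3\geq0$ on $\Sigma$. Up to a constant, $f_2=\log\det A-\log\det(A+(L')^{-1})$. So the derivatives of $f_1,f_2,f_3$ are $H$, $G-H'$, $G$, all positive definite.

\begin{lem}\label{lem: Sigma}
\begin{enumerate}
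\item $\Sigma$ is a compact set of positive definite matrices, on which $D\cF>0$.
\item Let $A\in\Sigma$, $A'>0$ and $A'\neq A$. If $A'\geq A$ then $\cF(A')>0$, and if $A'\leq A$ then $\cF(A')<0$.
\item There is $c>0$ such that for $A,A'\in\Sigma$, the least eigenvalue of $A-A'$ is at most $-c|A-A'|$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Sigma$, the bound on $\det(A+L)$ bounds $A$, and $a_2\det A\geq a_3\det(I+L'A)\geq a_3$. With the formula for $D\cF$ this gives (1). For (2), note that $g_1$ is strictly increasing. Also $g_3$ is the product of a positive increasing function and an increasing function which is nonnegative at $A$.

If (3) fails, there are $A_j\to A$ and $A_j'\to A'$ in $\Sigma$ such that $(A_j-A_j')/|A_j-A_j'|\to E\geq0$. If $A\neq A'$, this contradicts (2). If $A=A'$, it gives $D\cF(A)E=0$, contradicting (1).
\end{proof}

\begin{rmk}\label{rmk: viscosity}
Let $U\in C^{1,1}$ with $D^2U\in\Sigma$ a.e. If $\phi$ touches $U$ from below at $x$, Jensen's lemma \cite[Lemma A.3]{CIL} gives a limit $A\in\Sigma$ of Hessians at nearby points with $A\geq D^2\phi(x)$, and similarly from above. By (2), $U$ is a viscosity solution of $\cF=0$ with respect to test functions with positive definite Hessian. Next, $\cF$ and $\det(\cdot+L)$ are affine combinations of minors, and minors of the Hessian are weak-$*$ continuous on $W^{2,\infty}$. So the inclusion $D^2U\in\Sigma$ passes to locally uniform limits. Both arguments still apply when the coefficients depend continuously on $(x,DU)$ and converge uniformly.
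\end{rmk}

\begin{lem}\label{lem: jacobi}
Let $U$ be smooth in a ball, with $D^2U\in\Sigma$. If $f_1(D^2U)$ attains its supremum in the ball, then $U$ is a quadratic polynomial.
\end{lem}

\begin{proof}
Evaluate all quantities at $A=D^2U$. For symmetric matrices $P,P',P''$ write
\[
\Delta_P:=P^{kl}\partial_{kl},\qquad[P,P',P'']:=P^{ia}(P')^{jb}(P'')^{kc}U_{ijk}U_{abc}.
\]
The bracket is symmetric and trilinear. If its arguments are positive definite, it is positive unless $D^3U=0$. Differentiating the logarithmic determinants twice, we get
\begin{align*}
\Delta_Pf_1&=P^{kl}H^{ij}U_{ijkl}-[H,H,P],\\
\Delta_Hf_2&=H^{kl}(G-H')^{ij}U_{ijkl}-[G,G,H]+[H',H',H],\\
\Delta_Hf_3&=H^{kl}G^{ij}U_{ijkl}-[G,G,H].
\end{align*}
The fourth derivatives cancel in the differences
\begin{equation}\label{eqn: commutator}
\begin{aligned}
\Delta_{G-H'}f_1-\Delta_Hf_2&=[G-H',H,G+H'-H],\\
\Delta_Gf_1-\Delta_Hf_3&=[G,H,G-H].
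\end{aligned}
\end{equation}
All the arguments on the right are positive definite, since $G>H$ and $G>H'$.

Differentiating $\cF=0$ once gives $\sum_ig_i\nabla f_i=0$. Differentiate again and contract with $H$, which we also use for the inner products of gradients. Since $\nabla g_1=g_1\nabla f_1=-\nabla g_3$ and $\nabla g_2=g_2(\nabla f_3-\nabla f_2)$, we find
\begin{align*}
\sum_ig_i\Delta_Hf_i&=-g_1|\nabla f_1|^2+g_1\nabla f_1\cdot\nabla f_3-g_2\nabla f_2\cdot\nabla f_3+g_2|\nabla f_2|^2\\
&=-g_1\nabla f_1\cdot(\nabla f_1-2\nabla f_3)+g_2|\nabla f_2|^2+g_3|\nabla f_3|^2.
\end{align*}
In the second line we substituted $g_2\nabla f_2=-g_1\nabla f_1-g_3\nabla f_3$. Combining this with \eqref{eqn: commutator} and $g_3\geq0$,
\[
\Delta_{D\cF}f_1+g_1(\nabla f_1-2\nabla f_3)\cdot\nabla f_1\geq g_2[G-H',H,G+H'-H]\geq0.
\]
By the strong maximum principle $f_1$ is constant, and then $D^3U=0$.
\end{proof}

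\begin{prop}\label{prop: liouville}
If $U\in C^{1,1}_{loc}(\R^n)$ and $D^2U\in\Sigma$ a.e., then $U$ is a quadratic polynomial.
\end{prop}

\begin{proof}
Suppose not. Let $\mathcal O$ be the open set where $U$ is smooth. By Lemma~\ref{lem: savin}, applied to a constant sequence, $\mathcal O$ has full measure. Choose $x_j\in\mathcal O$ with $f_1(D^2U(x_j))\to\sup_{\mathcal O}f_1(D^2U)$, and let
\[
r_j:=\sup\Bigl\{r\Bigm|B_r(x_j)\subset\mathcal O,\ r\sup_{B_r(x_j)}|D^3U|\leq1\Bigr\}\in(0,\infty).
\]
Let $U_j$ be $r_j^{-2}U(x_j+r_j\,\cdot)$ minus its affine part at $0$. A subsequence converges locally uniformly to some $V$ with $D^2V\in\Sigma$ a.e. In $B_1$ we have $|D^3U_j|\leq1$, so the convergence there is smooth by Schauder estimates. By Lemma~\ref{lem: jacobi}, $V$ equals a quadratic polynomial $q$ in $B_1$.

We claim that $V-q=o(|x-z|^2)$ at each $z\in\partial B_1$. By Lemma~\ref{lem: Sigma}(3), the difference quotients of $V$ satisfy the Pucci inequalities $\mathcal M^-\leq0\leq\mathcal M^+$ with fixed ellipticity constants, almost everywhere and hence in the viscosity sense (see \cite{CC} for these operators). So does each of the Lipschitz functions $\partial_i(V-q)$, and so does any limit $g$ of the rescalings $r^{-1}\partial_i(V-q)(z+r\,\cdot)$ as $r\to0$. Such a $g$ is Lipschitz and vanishes on a half-space, say $\{x_n\leq0\}$.

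Suppose $a:=\sup_{x_n>0}g/x_n>0$. Translating horizontally, rescaling and passing to a limit, we may assume the supremum is attained. Then $g=a\max(x_n,0)$ by the strong maximum principle, and this function violates $\mathcal M^-\leq0$ at the origin. Thus $g\leq0$, and in the same way $g\geq0$. The claim follows.

Lemma~\ref{lem: savin} now applies at every point of the closed unit ball. Hence $U_j\to V$ smoothly in a neighborhood of it. As $D^3V=0$ on the closed ball, there is $\epsilon>0$ such that $(1+\epsilon)|D^3U_j|\leq1$ in $B_{1+\epsilon}$ for large $j$. This contradicts the definition of $r_j$.
\end{proof}

\section{Proofs of the main theorems}\label{sec: proofs}

\begin{proof}[Proof of Theorem~\ref{thm: holder}]
Proposition~\ref{prop: pointwise} gives $|T^+X_1-T^+X_0|^{2n-1}\lesssim|X_1-X_0|$. On $S_2$, the point $T^-X$ is the image of $(X,T^+X)$ under the smooth map described after \eqref{eqn: chord}, so $T^-$ obeys the same estimate. The inverses are covered by symmetry.
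\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: stay away}]
Here constants depend only on $\Omega$, $\Lambda$ and $Q_0$.

\emph{Step 1: no mass splits near $\{\theta=0\}$.} The marginals of $\gamma^-$ are absolutely continuous. So for $\gamma^-$-a.e.\ $(X,Y)$, the gradients of $u$ and $v$ are differentiable at $X$ and $Y$, and \eqref{eqn: jacobian} and its barred version hold. Such a point minimizes $F$. If $s=-\theta(X,Y)$ is small, apply Lemma~\ref{lem: expansion} with $\beta(s)=s$, $k=1$, $\Phi=0$, and then Lemma~\ref{lem: two point}(1). We obtain
\[
9-Cs\leq J(X)\bar J(Y)\leq\frac{\rho(X)}{\rho(\bar T^+Y)}\cdot\frac{\bar\rho(Y)}{\bar\rho(T^+X)}\leq Q(Cs).
\]
Thus $\gamma^-$ gives no mass to $\{s\leq c_1r_0\}$, for some $c_1>0$. By \eqref{eqn: chord}, $s(\bar T^-Y,Y)\sim d(\bar T^+Y)$ for $Y\in\bar S_2$. So there is $c_2>0$ such that $\bar\mu^-(T^+E)=0$ for $E\subset\{d<c_2r_0\}$. By \eqref{eqn: balance},
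\begin{equation}\label{eqn: no splitting}
\bar\mu(T^+E)\leq\mu(E)\qquad\text{for Borel }E\subset\{d<c_2r_0\},
\end{equation}
and the barred statement holds as well.

\emph{Step 2: the barrier.} Fix $k\in(0,1)$ with $(1+2k)^2>Q_0$, and let $\delta=c_3r_0$ with $c_3$ small. Put
\[
\beta(s):=\delta+ks,\qquad z:=s+\frac\delta{1+k},\qquad\Phi:=\frac\delta2z^2-\frac{1-k^2}6z^3.
\]
Then $\Phi'=(\beta^2-s^2)/2$. Because $k<1$, the function $\Phi$ is positive for $0<z<z_+:=3\delta/(1-k^2)$, and vanishes at both endpoints.

Suppose $\Gamma$ contains a point with $|s|\leq\delta/4$. There $\delta/4\leq z\leq5\delta/4$, so $\Phi\gtrsim\delta^3$. Let $(X,Y)$ minimize $F-m\Phi(s)$ over the compact set $\{0\leq z\leq z_+\}$. Since $F\geq0$, we have $\Phi\gtrsim\delta^3$ at $(X,Y)$ too. So the minimum is interior and $z\sim\delta$. As $s+\beta=(1+k)z$ and $\beta=\delta/(1+k)+kz$, condition \eqref{eqn: regime} holds and $\beta\sim\delta$.

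By Lemma~\ref{lem: expansion}, if $c_3$ is small then $d(X)$ and $\bar d(Y)$ lie in $(0,c_2r_0)$, and $|T^+X-Y|+|\bar T^+Y-X|<r_0$. Take small neighborhoods $B$ of $X$ and $B'$ of $Y$. By \eqref{eqn: no splitting}, Lemma~\ref{lem: two point}(2) applies with
\[
K=\frac{\sup_B\rho}{\inf_{T^+B}\bar\rho},\qquad\bar K=\frac{\sup_{B'}\bar\rho}{\inf_{\bar T^+B'}\rho},\qquad K\bar K\leq Q(r_0).
\]
With the form $\cB$ of Lemma~\ref{lem: expansion}, it gives $(1+2k)^2-C\delta\leq Q_0$. This is false for small $c_3$. Hence $|\theta|>\delta/4$ on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: optimal}]
Constants may now depend on the smooth densities. By Theorem~\ref{thm: stay away}, $|\theta|\gtrsim1$ on $\Gamma$. Hence $S_2$ and $\bar S_2$ are compact, and $\ell\gtrsim1$ on $S_2$. Put $Z:=S_2\cup\bar T^+(\bar S_2)$.

\emph{Step 1: $T^+$ is smooth on $M\setminus Z$.} We use the interior regularity theorem of \cite{MTW,TW} (see also \cite{LTW}). It applies to a smooth cost which is twisted in both variables, nondegenerate, and satisfies the strong Ma-Trudinger-Wang condition. If the target is $c$-convex with respect to the source, and the densities are smooth and bounded away from zero and infinity, it asserts that the potential is smooth in the open source domain.

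Given $X_0\notin Z$, let $V$ be a small coordinate ball about $T^+X_0$. Then $\bar T^+(V)$ is a small neighborhood of $X_0$ disjoint from $Z$. By \eqref{eqn: balance}, $T^+$ is the optimal map between the restrictions of the measures to $\bar T^+(V)$ and $V$. The conditions on the cost hold near $(X_0,T^+X_0)$ because $\theta>0$ there \cite{KM}. Also $V$ is $c$-convex, since small balls have convex images under a compact family of smooth local diffeomorphisms. So $T^+$ is smooth near $X_0$. For $n=1$ this follows directly from \eqref{eqn: balance}.

\emph{Step 2: estimate at points of $Z$.} We claim that
\begin{equation}\label{eqn: at Z}
|T^+X-T^+X'|\sim|X-X'|\qquad(X'\in Z,\ X\in M).
\end{equation}
By symmetry we may take $X'\in S_2$. The upper bound is Proposition~\ref{prop: pointwise}. The lower bound follows from \eqref{eqn: growth}, since
\[
|X-X'|^2\lesssim F(X,T^+X')+F(X',T^+X)=\inner{X-X'}{T^+X-T^+X'}.
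\]

For the next two steps we set up coordinates. Given $X_0$ and $Y_0=T^\pm X_0$, let $x\mapsto X(x)$ parametrize $M$ as a graph over $T_{X_0}M\cong\R^n$, with $X(0)=X_0$. Put $w(x):=F(X(x),Y_0)\geq0$. With $Y=T^\pm X(x)$, whenever this is defined,
\begin{equation}\label{eqn: Dw}
Dw(x)=DX(x)^T(Y-Y_0).
\end{equation}
As $|\theta|\gtrsim1$, for small $x$ the point $Y$ is a smooth function of $(x,Dw)$ and $|Dw|\sim|Y-Y_0|$, uniformly in $X_0$. The Hessian of $F(\cdot,Y)$ at $X(x)$ has matrix
\begin{equation}\label{eqn: matrix}
D^2w-\inner{D^2X}{Y-Y_0}=:D^2w+\cA(x,Dw),\qquad\cA(0,0)=0.
\end{equation}

\emph{Step 3: the Lipschitz bound.} Suppose $X_j\notin Z$ and $|DT^+(X_j)|\to\infty$. By Step 1, $r_j:=\dist(X_j,Z)\to0$. Use the coordinates above at $(X_j,T^+X_j)$, and let $w_j(x):=r_j^{-2}w(r_jx)$. Then $|D^2w_j(0)|\to\infty$.

Applying \eqref{eqn: at Z} with a point of $Z$ nearest to $X_j$ gives $|T^+X-T^+X_j|\lesssim r_j+|X-X_j|$. So $Dw_j$ is locally bounded, and along a subsequence $w_j\to w_\infty\geq0$ locally uniformly on $\R^n$, with $w_\infty(0)=0$. The inequality $F\geq0$ and \eqref{eqn: Dw} give $w_j(x')\geq w_j(x)+Dw_j(x)\cdot(x'-x)-O(r_j)$ on bounded sets. Hence $w_\infty$ is convex.

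Let $Z_j$ be the set $Z$ in the rescaled coordinates, and let $x'\in Z_j$ lie in a fixed bounded set, with $j$ large. By \eqref{eqn: at Z} and \eqref{eqn: Dw} we have $|Dw_j(x')|\gtrsim1$, and $|Dw_j(x)-Dw_j(x')|\lesssim|x-x'|$ for $|x-x'|\leq1$. Since $w_j\geq0$, these force $w_j(x')\geq c_4$, for a constant $c_4>0$ independent of the bounded set. Thus each compact subset of $\mathcal O:=\{w_\infty<c_4\}$ misses $Z_j$ for large $j$.

Off $Z_j$ the function $w_j$ is smooth. The equation $\det A^+=d\rho/\bar\rho(T^+)$ takes the form
\[
\det\bigl(D^2w_j+\cA_j(x,Dw_j)\bigr)=\psi_j(x,Dw_j),\qquad D^2w_j+\cA_j>0.
\]
Along a subsequence, $\cA_j\to0$ and $\psi_j$ tends to a constant $\psi>0$, smoothly on bounded sets. So $\det D^2w_\infty=\psi$ in $\mathcal O$ in the viscosity sense, equivalently in the Aleksandrov sense.

By Caffarelli's localization theorem \cite{Caffarelli}, the closed convex set $\{w_\infty=0\}\subset\mathcal O$ is either a point or has no extreme points. In the second case it contains a line. Then $w_\infty$ is constant in one direction, contradicting $\psi>0$. So small sublevel sets of $w_\infty$ are compact subsets of $\mathcal O$, and $w_\infty$ is smooth near $0$ by Pogorelov's interior regularity theorem (see \cite[Chapter 3]{Figalli}). Lemma~\ref{lem: savin} now shows that $D^2w_j(0)$ is bounded, a contradiction.

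Therefore $DT^+$ is bounded on $M\setminus Z$. A minimizing geodesic of $M$ either misses $Z$ or contains a point where \eqref{eqn: at Z} applies, so $T^+$ is Lipschitz. By symmetry so is $\bar T^+$. As in the proof of Theorem~\ref{thm: holder}, so are $T^-$ and $\bar T^-$. In particular $u,v\in C^{1,1}$.

\emph{Step 4: the interior of $S_2$.} Since $T^-$ is bi-Lipschitz, for a.e.\ $X$ in the interior of $S_2$ the gradient of $u$ is differentiable at $X$ and that of $v$ is differentiable at $Y:=T^-X$. Put
\[
A:=\nabla^2u+\inner YNh\geq0,\qquad\bar A:=\nabla^2v+\inner X{\bar N}\bar h,
\]
and let $P$ be the invertible map $P_X:T_Y\bar M\to T_XM$. Differentiating $\nabla u(X)=P_XY$ and $\nabla v(Y)=P_YX$ gives $A=P\,DT^-$ and $\bar A\,DT^-=P^*$. Hence $A>0$ and $\bar A=P^*A^{-1}P$. The Jacobian of $T^-$ is $\det A/|\theta|$, where $\theta=\theta(X,Y)$. With $L:=\ell h$ and $L':=\bar\ell\,(P^*)^{-1}\bar hP^{-1}$, we also have
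\[
J(X)=\frac{\det(A+L)}{d(X)},\qquad\bar J(Y)=\frac{\theta^2\det(A^{-1}+L')}{\bar d(Y)}.
\]
By \eqref{eqn: balance}, the density of $\mu^-$ on $S_2$ is $\rho-\bar\rho(T^+)J$, and similarly for $\bar\mu^-$. So $T^-_\#\mu^-=\bar\mu^-$ becomes
\[
\rho(X)-\bar\rho(T^+X)J(X)=\bigl(\bar\rho(Y)-\rho(\bar T^+Y)\bar J(Y)\bigr)\frac{\det A}{|\theta|}\geq0.
\]
This says that $A$ belongs to the set $\Sigma$ of \eqref{eqn: Sigma}, with
\[
a_1=\frac{\bar\rho(T^+X)}{\rho(X)d(X)},\qquad a_2=\frac{\bar\rho(Y)}{\rho(X)|\theta|},\qquad a_3=\frac{\rho(\bar T^+Y)|\theta|}{\rho(X)\bar d(Y)}.
\]
The points $Y$ and $T^+X$ are smooth functions of $(X,\nabla u(X))$. So is $\bar T^+Y$, being the other endpoint of the chord of $\Omega$ from $X$ in the direction $\bar N(Y)$.

Fix $X_0$ in the interior of $S_2$, and use the coordinates \eqref{eqn: matrix} at $(X_0,T^-X_0)$. We have shown that $D^2w+\cA(x,Dw)\in\Sigma(x,Dw)$ a.e., where the coefficients of $\Sigma(x,p)$ are smooth. By Remark~\ref{rmk: viscosity}, along some sequence $r_j\to0$ the functions $r_j^{-2}w(r_j\,\cdot)$ converge to an entire function with Hessian in $\Sigma(0,0)$ a.e. By Proposition~\ref{prop: liouville} the limit is a quadratic polynomial. Remark~\ref{rmk: viscosity} and Lemma~\ref{lem: savin} then show that $w$ is smooth near $0$.

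Thus $T^\pm$ are smooth in the interior of $S_2$. By symmetry $\bar T^+$ is smooth in the interior of $\bar S_2$, and since it is bi-Lipschitz, its inverse is smooth on the image. With Step 1 this covers the complement of $\partial S_2\cup\bar T^+(\partial\bar S_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: sphere}]
Choose $K\in(1,K_n)$ with $Q(2)<K^2$. For $t\in[0,1]$ let $\rho_t:=(1-t)/\Hn(\Sn)+t\rho$, and define $\bar\rho_t$ in the same way. These densities also satisfy $Q(2)<K^2$, and the corresponding functions $F_t$ depend continuously on $t$. Let $I$ be the set of $t$ for which $F_t>0$ on $\{\theta\leq0\}$. It is relatively open, and it contains $0$ because $F_0=1-b$. For $t\in I$ we have $\gamma_t^-=0$, so $F_t\geq c(n,K)$ on $\{\theta\leq0\}$ by Proposition~\ref{prop: sphere}. Hence $I$ is closed, and $1\in I$. This gives $S_0=S_2=\bar S_2=\emptyset$. The assertions about $T^+$ follow from Remark~\ref{rmk: monge} and Theorem~\ref{thm: optimal}.

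For sharpness let $K>K_n$, and write $B_r$ for the geodesic ball about the north pole. Take $\rho$ proportional to $K$ on $B_{\pi/4}$ and to $1$ elsewhere, and $\bar\rho(Y):=\rho(-Y)$. Then $Q(2)=K^2$, and $\mu(B_{\pi/4})>\bar\mu(B_{3\pi/4})$ by \eqref{eqn: Kn}. A slight mollification keeps this strict inequality and does not increase $Q(2)$. Since $T^+$ moves points a distance at most $\pi/2$, it cannot push $\mu$ forward to $\bar\mu$. By Remark~\ref{rmk: monge} there is no Monge solution.
\end{proof}

\end{document}
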